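\documentclass{amsart}
\usepackage{amsmath,amssymb}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\renewcommand{\O}{\mathcal{O}}
\newcommand{\Par}{\mathcal{P}}
\newcommand{\Q}{\mathcal{Q}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\I}{\mathcal{I}}
\newcommand{\Gr}{\mathrm{Gr}}
\newcommand{\Res}{\operatorname{Res}}
\newcommand{\gt}{\tilde{g}^{(k)}}
\newcommand{\gk}{g^{(k)}}
\newcommand{\tfg}{\tilde{\mathfrak{g}}^{(k)}}
\newcommand{\fg}{\mathfrak{g}^{(k)}}
\numberwithin{equation}{section}
\theoremstyle{definition}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defn}[thm]{Definition}
\newtheorem{example}[thm]{Example}

\title[Double Katalan functions and positivity]{Double Katalan functions and
positivity in the equivariant $K$-homology of the affine Grassmannian}
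\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Ikeda, Iwao, and Naito showed that the closed $k$-Schur Katalan functions
represent the Schubert structure sheaves in the $K$-homology of the affine
Grassmannian of $SL_{k+1}$. We extend their theorem to torus-equivariant
$K$-homology, with a raising operator formula for every Schubert structure
sheaf and every boundary ideal sheaf. This solves a problem of Ikeda,
Shimozono, and Yamaguchi.

We also prove the three remaining conjectures of Blasiak, Morse, and Seelinger
on the signs in expansions of closed $k$-Schur Katalan functions, and Kumar's
positivity conjecture for the equivariant Pontryagin product in type $A$.
The latter gives the positivity of the Schubert structure constants in the
equivariant quantum $K$-theory of the complete flag variety of type $A$.
\end{abstract}

\maketitle

\section{Introduction}

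Let $\Gr$ be the affine Grassmannian of $SL_n$, where $n=k+1\ge2$. Lam,
Schilling, and Shimozono \cite{LSS} realized $K_*(\Gr)$ as a ring of symmetric
functions. It has two Schubert bases, indexed by the set $\Par^k$ of partitions
with parts at most $k$. The $K$-$k$-Schur functions $\gk_\lambda$ represent the
ideal sheaves of the boundaries of Schubert varieties, and the closed
$K$-$k$-Schur functions $\gt_\lambda$ represent the structure sheaves.

Blasiak, Morse, and Seelinger \cite{BMS} defined Katalan functions
$\fg_\lambda$ and $\tfg_\lambda$ by raising operators. With $\sigma$ the ring
automorphism $h_r\mapsto h_0+\dots+h_r$, one has
\begin{equation}\label{eq:old}
\gt_\lambda=\sigma(\tfg_\lambda),\qquad \gk_\lambda=\fg_\lambda .
\end{equation}
The second identity was proved in \cite{BMS}. The first is
\cite[Conjecture 2.12 (a)]{BMS}, and is the main theorem of Ikeda, Iwao, and
Naito \cite{IIN}.

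Ikeda, Shimozono, and Yamaguchi \cite{ISY} represented the two Schubert bases of
the torus-equivariant ring $K_*^T(\Gr)$ by series $\gt_\lambda(y|b)$ and
$\gk_\lambda(y|b)$, defined through Demazure operators. They asked for an
equivariant version of \eqref{eq:old}. Under the restriction
$\lambda_1+\ell(\lambda)\le n$, determinantal formulas were found by Ikeda,
Iwao, Naito, and Yamaguchi \cite{IINY}. Our main result treats all $\lambda$. It
uses the \emph{double Katalan functions} $\tfg_\lambda(y|b)$ and
$\fg_\lambda(y|b)$ of Definition \ref{def:main}, which are given by the raising
operators of \cite{BMS} acting on flagged equivariant analogues of the $h_r$.

\begin{thm}\label{thm:main}
For every $\lambda\in\Par^k$,
\[
\gt_\lambda(y|b)=\sigma\bigl(\tfg_\lambda(y|b)\bigr),\qquad
\gk_\lambda(y|b)=\fg_\lambda(y|b).
\]
\end{thm}

At $b=0$ this is \eqref{eq:old}. The proof adds one row at a time, and needs
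neither a Pieri rule nor the straightening of Katalan functions.

Conjecture 2.12 of \cite{BMS} has six parts. For (a), (b), and (f), see
\cite{IIN}. Parts (c), (d), and (e) predict alternating signs. Fang and Gao
\cite{FG1,FG2} proved them in special cases, including strictly decreasing
$\lambda$. We prove them in general. Let $G_\kappa$ be the stable Grothendieck
polynomial, and $G_\kappa^\perp$ the adjoint of multiplication by it for the
Hall inner product.

\begin{thm}\label{thm:BMS}
Let $\lambda\in\Par^k$, and let $\kappa$ be any partition.
\begin{enumerate}
\item The coefficient of $\tfg_\mu$ in $G_\kappa^\perp\tfg_\lambda$ lies in
$(-1)^{|\lambda|-|\kappa|-|\mu|}\Z_{\ge0}$.
\item The coefficient of $\tilde{\mathfrak g}^{(k+1)}_\mu$ in $\tfg_\lambda$
lies in $(-1)^{|\lambda|-|\mu|}\Z_{\ge0}$.
\item The coefficient of $\gk_\mu$ in $\tfg_\lambda$ lies in
$(-1)^{|\lambda|-|\mu|}\Z_{\ge0}$.
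\end{enumerate}
\end{thm}

Part (c) of the conjecture is the case $\kappa=(1^m)$ of (1), and parts (d) and
(e) are (2) and (3). The same method controls products, even equivariantly.
Write
\[
\gt_\lambda(y|b)\,\gt_\mu(y|b)=\sum_\nu\tilde c_{\lambda\mu}^{\,\nu}\,\gt_\nu(y|b),
\qquad
\gk_\lambda(y|b)\,\gk_\mu(y|b)=\sum_\nu c_{\lambda\mu}^{\nu}\,\gk_\nu(y|b),
\]
and let $R_+=\Z_{\ge0}[e^{-\alpha_1}-1,\dots,e^{-\alpha_k}-1]$, where the
$\alpha_i$ are the simple roots.

\begin{thm}\label{thm:prod}
For all $\lambda,\mu,\nu\in\Par^k$, both $\tilde c_{\lambda\mu}^{\,\nu}$ and
$c_{\lambda\mu}^{\nu}$ lie in $(-1)^{|\lambda|+|\mu|-|\nu|}R_+$.
\end{thm}

For $\tilde c_{\lambda\mu}^{\,\nu}$ this is Kumar's conjecture
\cite[Conjecture 3.3]{Ku2} for $SL_n$, written in the sign convention for
characters of \cite{ISY}. For $c_{\lambda\mu}^\nu$, the non-equivariant
statement was conjectured in \cite{LSS}. Brahma \cite{Bra} recently settled the
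case where $\lambda$ is a single row, equivariantly for $c_{\lambda\mu}^\nu$ and
non-equivariantly for $\tilde c_{\lambda\mu}^{\,\nu}$.

\begin{cor}\label{cor:QK}
In $QK_T(SL_n/B)$, the coefficient of $Q^\beta\O^w$ in $\O^u\star\O^v$ lies in
$(-1)^{\ell(u)+\ell(v)-\ell(w)}R_+$, for all $u,v,w\in S_n$ and all degrees
$\beta$.
\end{cor}

This is the positivity conjecture of quantum $K$-theory for the complete flag
variety of type $A$; see \cite{LM,BM} and \cite[Conjecture 1.10]{Ku2}. For
minuscule flag varieties, non-equivariant positivity is a theorem of Buch,
Chaput, Mihalcea, and Perrin \cite{BCMP}.

\subsection*{Future works and related results}
Lemma \ref{lem:row} is a form of the classical Gysin formula for a projective
bundle, and iterating such formulas is a familiar technique \cite{DP}. Catalan
functions have been related to Demazure operators in \cite{BMP}, and to towers
of projective bundles in \cite{Ka2}.

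The proofs of Theorems \ref{thm:BMS} and \ref{thm:prod} follow the strategy of
Brion \cite{Bri}, which combines transversality with Kawamata--Viehweg
vanishing. We use the mixing spaces of Anderson, Griffeth, and Miller
\cite{AGM}; for Kac--Moody versions see \cite{BK}. The Pontryagin product is not
induced by an algebraic map $\Gr\times\Gr\to\Gr$. We get around this by the
fusion idea of Beilinson and Drinfeld, placing the two factors at different
points of the affine line. The additional ingredient is that the dual Schubert
classes extend to a smooth Quot scheme containing this product, where
transversality can be arranged. Related geometry is used for a different
positivity problem in \cite{GKLX}. Bai and Guo \cite{BG} recently proved another
positivity conjecture, the $k$-Schur positivity of $\gk_\lambda$.

We treat only type $A$, and we do not obtain combinatorial rules for the
coefficients in Theorems \ref{thm:BMS} and \ref{thm:prod}. Both points call for
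further work.

\subsection*{Organization}
Section \ref{sec:def} fixes notation and defines the double Katalan functions.
Theorem \ref{thm:main} is proved in Section \ref{sec:main}, and Theorems
\ref{thm:BMS} and \ref{thm:prod} in Section \ref{sec:pos}. Section \ref{sec:QK}
derives Corollary \ref{cor:QK}.

\section{Basic definitions}\label{sec:def}

\subsection{Affine Grassmannian elements}
Let $s_i$ $(i\in\Z/n\Z)$ be the Coxeter generators of the affine symmetric group
$\tilde S_n$. We adjoin an element $\tau$ of infinite order with
$\tau s_i\tau^{-1}=s_{i+1}$. Let $\Par^k_\ell\subset\Par^k$ consist of the
partitions with at most $\ell$ nonzero parts. For $\lambda\in\Par^k_\ell$, the
word
\[
x_\lambda=(s_{\lambda_\ell-\ell}\cdots s_{1-\ell})\cdots
(s_{\lambda_2-2}\cdots s_{-1})(s_{\lambda_1-1}\cdots s_0)
\]
is reduced, and $\lambda\mapsto x_\lambda$ is a bijection from $\Par^k$ to the
minimal coset representatives of $\tilde S_n/S_n$ \cite{LaM}. Write
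$\mu\le_k\lambda$ if $x_\mu\le x_\lambda$ in the Bruhat order. Moving the copies
of $\tau$ to the right gives
\begin{equation}\label{eq:word}
\tau^\ell x_\lambda=(s_{\lambda_\ell}\cdots s_1\tau)\cdots
(s_{\lambda_2}\cdots s_1\tau)(s_{\lambda_1}\cdots s_1\tau).
\end{equation}
This word does not involve $s_0$.

\subsection{$K$-theoretic double $k$-Schur functions}
Let $T\subset GL_n$ be the diagonal torus, with representation ring
$R=\Z[e^{\pm a_1},\dots,e^{\pm a_n}]$. Put $\alpha_i=a_i-a_{i+1}$ and
$b_i=1-e^{-a_i}$, with indices modulo $n$, so that $R\subset\Z[[b]]$. Let
$\Lambda$ be the ring of symmetric functions in $y$. Set
\[
\Omega(z)=\sum_{r\ge0}h_rz^r,\qquad
\Omega_m=\prod_{j=1}^m\Omega(b_j),\qquad U_m=\prod_{j=1}^m(1-b_j).
\]
We extend $\sigma$ and $G_\kappa^\perp$ to $\Lambda[[b]]$ coefficientwise. Note
that $\sigma\Omega(z)=\Omega(z)/(1-z)$.

For $1\le i\le k$, let $s_i$ exchange $b_i$ and $b_{i+1}$, and let
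$\partial_i=(b_i-b_{i+1})^{-1}(1-s_i)$. Let $\omega$ be the substitution
$b_j\mapsto b_{j+1}$. Define operators on $\Lambda[[b]]$ by
\[
\tau f=\Omega(b_1)\,\omega(f),\qquad
T_i=\frac{s_i-1}{1-e^{\alpha_i}}=(1-b_i)\partial_i,\qquad
T_0=\tau^{-1}T_1\tau,\qquad D_i=T_i+1 .
\]
Then $\tau T_i\tau^{-1}=T_{i+1}$ for all $i$, and
$\tau^\ell f=\Omega_\ell\,\omega^\ell(f)$. For $1\le i\le k$ we have
$D_if=\partial_i((1-b_{i+1})f)$. Following \cite{ISY}, put
\[
\gt_\lambda(y|b)=D_{x_\lambda}(1),\qquad \gk_\lambda(y|b)=T_{x_\lambda}(1),
\]
where the operators are composed along a reduced word.

\begin{thm}[\cite{ISY}]\label{thm:ISY}
We have $\gt_\lambda(y|b)=\sum_{\mu\le_k\lambda}\gk_\mu(y|b)$. At $b=0$ the two
families become $\gt_\lambda$ and $\gk_\lambda$. After restricting to the torus
of $SL_n$, their span is isomorphic as an algebra to $K_*^T(\Gr)$, with
$\gt_\lambda(y|b)$ corresponding to the structure sheaf of the Schubert variety
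of $x_\lambda$, and $\gk_\lambda(y|b)$ to the ideal sheaf of its boundary.
\end{thm}

\subsection{Double Katalan functions}
Let $\Delta_\ell^+=\{(i,j)\mid 1\le i<j\le\ell\}$. For $\lambda\in\Par^k_\ell$
and $1\le i\le\ell$, put
\begin{gather*}
\Delta^k(\lambda)=\{(i,j)\in\Delta^+_\ell\mid\lambda_i+j-i>k\},\\
m_i=\min(n,\lambda_i+\ell-i+1),\qquad m_i'=\min(n,\lambda_i+\ell-i).
\end{gather*}
Observe that
\begin{equation}\label{eq:mi}
m_i=\lambda_i+1+\#\{j\mid (i,j)\in\Delta_\ell^+\setminus\Delta^k(\lambda)\}.
\end{equation}
For $r\in\Z$ and $p\ge0$, define
\[
h_r^{(p)}(y|b_1,\dots,b_m)
=[z^r]\frac{\Omega(z)}{(1-z)^p}\prod_{j=1}^m\frac1{1-b_j/z}
=\sum_{s\ge0}\sigma^p(h_{r+s})\,h_s(b_1,\dots,b_m).
\]
For $\gamma\in\Z^\ell$, let
$k_\gamma=\prod_i h^{(i-1)}_{\gamma_i}(y|b_1,\dots,b_{m_i})$. The operators
$R_{ij}:\gamma\mapsto\gamma+\varepsilon_i-\varepsilon_j$ and
$L_j:\gamma\mapsto\gamma-\varepsilon_j$ act on the subscript $\gamma$ only; the
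numbers $m_i$ stay fixed. For $\Psi,\Phi\subset\Delta_\ell^+$, set
\[
K(\Psi;\Phi;\lambda\,|\,b)=\prod_{(i,j)\in\Phi}(1-L_j)
\prod_{(i,j)\in\Delta^+_\ell\setminus\Psi}(1-R_{ij})\;k_\lambda .
\]

\begin{defn}\label{def:main}
For $\lambda\in\Par_\ell^k$, the \emph{double Katalan functions} are
\begin{align*}
\tfg_\lambda(y|b)&=\omega^{-\ell}\Bigl(\frac{U_{m_1}\cdots U_{m_\ell}}
{U_\ell\,\Omega_\ell}\,K(\Delta^k(\lambda);\Delta^k(\lambda);\lambda\,|\,b)\Bigr),\\
\fg_\lambda(y|b)&=\omega^{-\ell}\Bigl(\frac{U_{m'_1}\cdots U_{m'_\ell}}
{\Omega_\ell}\,K(\Delta^k(\lambda);\Delta^{k+1}(\lambda);\lambda\,|\,b)\Bigr).
\end{align*}
\end{defn}

At $b=0$ the prefactors equal $1$, and we get the definitions of $\tfg_\lambda$
and $\fg_\lambda$ in \cite{BMS}. Theorem \ref{thm:main} will be proved for every
$\ell\ge\ell(\lambda)$, so the choice of $\ell$ does not matter.

\begin{example}
For $k=\ell=3$ and $\lambda=(2,1,1)$, we have $\Delta^3(\lambda)=\{(1,3)\}$ and
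$(m_1,m_2,m_3)=(4,3,2)$. The function $K$ in $\tfg_\lambda(y|b)$ is
\[
(1-L_3)(1-R_{12})(1-R_{23})\;
h_2^{(0)}(y|b_1,\dots,b_4)\,h_1^{(1)}(y|b_1,b_2,b_3)\,h_1^{(2)}(y|b_1,b_2).
\]
\end{example}

\section{Proof of Theorem \ref{thm:main}}\label{sec:main}

Put $P_m(z)=\prod_{j=1}^m(z-b_j)$. We expand $1/(z_i-b_j)$ in powers of $b_j$,
and $1/(1-z_i)$ in powers of $z_i$. All expressions below then lie in
$\Lambda[[z_1,\dots,z_\ell]][z_1^{-1},\dots,z_\ell^{-1}][[b]]$. The symbol
$\Res$ extracts the coefficient of $z_i^{-1}$ in each variable $z_i$.

\subsection{Adding a row}

\begin{lem}\label{lem:row}
Let $0\le r\le k$, and let $\phi(z)\in\Lambda[[b,z]]$ be symmetric in
$b_1,\dots,b_{r+1}$. Then
\[
D_r\cdots D_1\,\phi(b_1)=\Res\frac{U_{r+1}\,\phi(z)}{(1-z)P_{r+1}(z)},\qquad
T_r\cdots T_1\,\phi(b_1)=\Res\frac{U_r\,\phi(z)}{P_{r+1}(z)}.
\]
\end{lem}

\begin{proof}
We have
\[
\phi(b_1)=\Res\frac{\phi(z)}{z-b_1}=\Res\frac{(1-b_1)\phi(z)}{(1-z)(z-b_1)}.
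\]
For $1\le i\le r$, the operators $D_i$ and $T_i$ commute with $\Res$, and with
multiplication by $\phi(z)/(1-z)$, by $\phi(z)$, and by any factor free of
$b_i,b_{i+1}$. It remains to apply, for $i=1,\dots,r$ in turn, the identities
\[
D_i\frac{1-b_i}{z-b_i}=\frac{(1-b_i)(1-b_{i+1})}{(z-b_i)(z-b_{i+1})},\qquad
T_i\frac1{z-b_i}=\frac{1-b_i}{(z-b_i)(z-b_{i+1})}.\qedhere
\]
\end{proof}

\subsection{A residue formula}
Products over $(i,j)\notin\Psi$ are taken within $\Delta_\ell^+$.

\begin{prop}\label{prop:res}
For $\lambda\in\Par^k_\ell$,
\begin{align}
\tau^\ell\gt_\lambda(y|b)&=\Res\prod_{(i,j)\notin\Delta^k(\lambda)}
\frac{z_i-z_j}{1-z_j}\;\prod_{i=1}^\ell
\frac{U_{m_i}\,\Omega(z_i)}{(1-z_i)P_{m_i}(z_i)},\label{eq:res1}\\
\tau^\ell\gk_\lambda(y|b)&=\Res
\frac{\prod_{(i,j)\notin\Delta^k(\lambda)}(z_i-z_j)}
{\prod_{(i,j)\notin\Delta^{k+1}(\lambda)}(1-z_j)}\;\prod_{i=1}^\ell
\frac{U_{m'_i}\,\Omega(z_i)}{P_{m_i}(z_i)}.\label{eq:res2}
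\end{align}
\end{prop}

\begin{proof}
We use induction on $\ell$, the case $\ell=0$ being trivial. Let $r=\lambda_\ell$
and $\bar\lambda=(\lambda_1,\dots,\lambda_{\ell-1})$. As in \eqref{eq:word},
\[
\tau^\ell\gt_\lambda(y|b)=D_r\cdots D_1\,\tau
\bigl(\tau^{\ell-1}\gt_{\bar\lambda}(y|b)\bigr),
\]
and the same holds for $\gk_\lambda(y|b)$ with $T_i$ in place of $D_i$.

In the integrands for $\bar\lambda$, the parameters $b$ occur only through
factors $P_m(z_i)$ and $U_m$ with $m\le n$. The substitution $\omega$ fixes $P_n$
and $U_n$, while
\begin{equation}\label{eq:rot}
\omega\frac1{P_m(z_i)}=\frac{z_i-b_1}{P_{m+1}(z_i)},\qquad
\omega U_m=\frac{U_{m+1}}{1-b_1}\qquad(m<n).
\end{equation}
Fix $i<\ell$. The indices attached to row $i$ of $\bar\lambda$ are
\[
\bar m_i=\min(n,\lambda_i+\ell-i),\qquad \bar m_i'=\min(n,\lambda_i+\ell-i-1).
\]
Thus $\bar m_i<n$ exactly when $(i,\ell)\notin\Delta^k(\lambda)$, and
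$\bar m'_i<n$ exactly when $(i,\ell)\notin\Delta^{k+1}(\lambda)$. Moreover,
$\omega$ turns the indices $\bar m_i,\bar m_i'$ into $m_i,m_i'$.

Now apply $\tau=\Omega(b_1)\omega$ to the formula for $\bar\lambda$. Write
$z_\ell$ for $b_1$ in $\Omega(b_1)$ and in the new factors $z_i-b_1$ and $1-b_1$
produced by \eqref{eq:rot}. After taking residues in $z_1,\dots,z_{\ell-1}$, we
obtain a series $\phi(z_\ell)\in\Lambda[[b,z_\ell]]$ whose value at $z_\ell=b_1$
is $\tau^\ell\gt_{\bar\lambda}(y|b)$, respectively
$\tau^\ell\gk_{\bar\lambda}(y|b)$. It is symmetric in $b_1,\dots,b_{r+1}$,
because $m_i\ge m_i'\ge\lambda_i+1\ge r+1$ for $i<\ell$. Lemma \ref{lem:row}
therefore applies. Since $m_\ell=r+1$ and $m_\ell'=r$, it supplies exactly the
remaining factors of \eqref{eq:res1} and \eqref{eq:res2}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Under extraction of the coefficient of $z^\gamma$, the operators $R_{ij}$ and
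$L_j$ correspond to multiplication by $z_j/z_i$ and $z_j$. Hence
\begin{equation}\label{eq:coef}
K(\Psi;\Phi;\lambda\,|\,b)=[z^\lambda]\,
\frac{\prod_{(i,j)\notin\Psi}(1-z_j/z_i)}{\prod_{(i,j)\notin\Phi}(1-z_j)}
\prod_{i=1}^\ell\frac{z_i^{m_i}\,\Omega(z_i)}{P_{m_i}(z_i)} .
\end{equation}
Take $\Psi=\Delta^k(\lambda)$. By \eqref{eq:mi}, the right-hand sides of
\eqref{eq:res1} and \eqref{eq:res2} are, respectively,
\[
U_{m_1}\cdots U_{m_\ell}\;\sigma K(\Psi;\Delta^k(\lambda);\lambda\,|\,b)
\quad\text{and}\quad
U_{m'_1}\cdots U_{m'_\ell}\;K(\Psi;\Delta^{k+1}(\lambda);\lambda\,|\,b).
\]
Apply $\tau^{-\ell}=\omega^{-\ell}\,\Omega_\ell^{-1}$, and use
$\sigma(U_\ell\Omega_\ell)=\Omega_\ell$ and $\sigma\omega=\omega\sigma$.
\end{proof}

\begin{example}\label{ex:k1}
Let $k=1$, $X=\Omega(b_1)/\Omega(b_2)$, and $x=e^{-\alpha_1}$. Omitting $(y|b)$,
formula \eqref{eq:res1} gives $\gt_{(1)}=(X-x)/(1-x)$,
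$\gt_{(1,1)}=X^{-1}(\gt_{(1)})^2$, and $\gt_{(1,1,1)}=X^{-1}(\gt_{(1)})^3$. Hence
\[
(\gt_{(1)})^2=x\,\gt_{(1,1)}-(x-1)\,\gt_{(1,1,1)},
\]
in agreement with Theorem \ref{thm:prod}.
\end{example}

\section{Proof of Theorems \ref{thm:BMS} and \ref{thm:prod}}\label{sec:pos}

In \S\ref{sec:quot} and \S\ref{sec:cells} we place the Schubert varieties inside
a smooth Quot scheme. In \S\ref{sec:dual} we construct classes on it that are
dual to the two Schubert bases. Each coefficient then becomes an Euler
characteristic on a smooth projective variety, and its sign is given by Lemma
\ref{lem:KV}.

We abbreviate ``simple normal crossings'' to snc. A \emph{face} of a smooth
variety with an snc divisor is an intersection of components of the divisor. The
variety itself counts as a face.

\subsection{The Quot scheme}\label{sec:quot}
Fix $\ell\ge1$. Let $F=\C[t]^n$, with $\C$-basis $e_j$ $(j\ge1)$ given by
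$e_{i+nr}=t^re_i$ for $1\le i\le n$. The torus $T$ acts on $t^re_i$ by $e^{a_i}$.
Let $\Q$ be the scheme of $\C[t]$-submodules $M\subset F$ of codimension $\ell$,
and let $\V$ be the vector bundle with fibres $F/M$.

The scheme $\Q$ is smooth and quasi-projective. It is the free quotient by
$GL_\ell$ of the variety $\tilde\Q$ of pairs
\[
(A,B)\in\operatorname{End}(\C^\ell)\times\operatorname{Hom}(\C^n,\C^\ell)
\]
such that the image of $B$ generates $\C^\ell$ under $A$. The quotient map
$F\to\C^\ell$ sends $t^re_i$ to $A^rBe_i$.

For a monic polynomial $p$ of degree $\ell$, let $\Q(p)\subset\Q$ be the reduced
locus where $A$ has characteristic polynomial $p$. It is closed in the
Grassmannian of quotients of $F/pF$. So it is projective, and $\det\V$ is ample
on it. The connected group $\mathcal G_p=GL_n(\C[t]/(p))$ acts on $\Q(p)$. We
write $\mathfrak g_p$ for its Lie algebra.

Let $B^+\subset GL_n$ be the upper triangular group. The connected group
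$H=(GL_\ell\times B^+)\ltimes\operatorname{Hom}(\C^\ell,\C^n)$ acts on
$\tilde\Q$ through the transformations
\[
(A,B)\longmapsto\bigl(g(A+B\psi)g^{-1},\,gBh^{-1}\bigr),\qquad
g\in GL_\ell,\ h\in B^+,\ \psi\in\operatorname{Hom}(\C^\ell,\C^n).
\]
This is a version of the feedback group of linear control theory \cite{Bru}. The
tangent spaces to its orbits project to subspaces $\mathcal D_M\subset T_M\Q$.

\begin{lem}\label{lem:trans}
For $M\in\Q(p)$, we have $\mathfrak g_p\cdot M+\mathcal D_M=T_M\Q$.
\end{lem}

\begin{proof}
Work at a lift $(A,B)$ of $M$, with quotient map $\varphi:F/pF\to\C^\ell$. An
element $X\in\mathfrak g_p$ gives the tangent vector $(0,B')$ with
$B'e_i=-\varphi(Xe_i)$. As $\varphi$ is onto, every $(0,B')$ occurs. It remains to
see that the matrices $[X,A]+B\psi$, with $X\in\operatorname{End}(\C^\ell)$, span
$\operatorname{End}(\C^\ell)$. A matrix $Y$ orthogonal to all of them for the
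trace form satisfies $[A,Y]=0$ and $YB=0$. Then $YA^rB=0$ for all $r$, so $Y=0$.
\end{proof}

\subsection{Schubert varieties and opposite cells}\label{sec:cells}
Let $\I\subset GL_n(\C[[t]])$ be the Iwahori subgroup of matrices that are lower
triangular modulo $t$. It acts on $\Q(t^\ell)$, which is a subvariety of the
affine Grassmannian of $GL_n$. Since
$\operatorname{Lie}\I+\operatorname{Lie}B^+=\mathfrak{gl}_n[[t]]$ and
$\operatorname{Lie}B^+\cdot M\subset\mathcal D_M$, Lemma \ref{lem:trans} gives
\begin{equation}\label{eq:Itrans}
\operatorname{Lie}\I\cdot M+\mathcal D_M=T_M\Q\qquad(M\in\Q(t^\ell)).
\end{equation}

Let $\C^\times$ act on $\Q$ by $\rho(s)e_j=s^je_j$. Its fixed points are the
submodules $M_J=\langle e_j\mid j\notin J\rangle$, where $J\subset\Z_{>0}$ has
$\ell$ elements and $j\in J$, $j>n$ imply $j-n\in J$. There are
$\binom{\ell+k}{k}=|\Par^k_\ell|$ of them. Let $\tau$ act by
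$e_j\mapsto e_{j+1}$, and let $s_i$ exchange $e_j$ and $e_{j+1}$ for all
$j\equiv i \pmod n$. By \eqref{eq:word}, the lattices
$M_\lambda=\tau^\ell x_\lambda F$ $(\lambda\in\Par^k_\ell)$ are fixed points of
$\rho$ in $\Q$. They are distinct, so they exhaust the fixed points. If
$M_\lambda=M_J$, let $\theta_\lambda$ be the section $\bigwedge_{j\in J}e_j$ of
$\det\V$. It is a $T$-eigenvector.

Let $X_\lambda=\overline{\I M_\lambda}$ be the Schubert variety, and let
$f_\lambda:Z_\lambda\to X_\lambda$ be the Bott--Samelson resolution for the word
\eqref{eq:word}. A point of $Z_\lambda$ is a sequence of flags
$F_0\supset F_1\supset\dots\supset F_n=tF_0$, starting from
$F_j=\langle e_i\mid i>j\rangle$. Reading the word from the left, a letter $s_i$
allows $F_i$ to change, and a letter $\tau$ replaces each $F_j$ by $F_{j+1}$
(where $F_{n+1}=tF_1$). The map $f_\lambda$ records the last $F_0$. The divisor
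$\partial Z_\lambda$ is the locus where some letter $s_i$ leaves the flag
unchanged. We use the following standard facts \cite[Chapters 7, 8]{Ku1}.
\begin{itemize}
\item $X_\lambda$ is normal of dimension $|\lambda|$, and it contains $M_\mu$ if
and only if $\mu\le_k\lambda$. In particular $\Par^k_\ell$ is a lower order ideal.
\item The cell $\I M_\lambda$ is the locus $\theta_\lambda\ne0$ in $X_\lambda$.
It is contracted to $M_\lambda$ by $\rho(s)$ as $s\to0$.
\item $Z_\lambda$ is smooth and projective, and $\partial Z_\lambda$ is an snc
divisor with $\I$-stable faces. Both $T$ and $\rho$ have finitely many fixed
points on $Z_\lambda$.
\item $f_\lambda$ is equivariant for $\I$ and $\rho$, and has connected fibres.
The preimage of $\I M_\lambda$ is $Z_\lambda\setminus\partial Z_\lambda$, which
maps isomorphically onto it.
\end{itemize}

For $M\in\Q$, let $V_j\subset F/M$ be the span of the images of
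$e_1,\dots,e_j$, and let $J(M)=\{j\mid V_j\ne V_{j-1}\}$. Then
$\lim_{s\to\infty}\rho(s)M=M_{J(M)}$. Define the \emph{opposite cell}
\[
C^\mu=\{M\in\Q\mid M_{J(M)}=M_\mu\}.
\]

\begin{lem}\label{lem:cell}
The set $C^\mu$ is an affine space of codimension $|\mu|$ in $\Q$, and its
preimage in $\tilde\Q$ is $H$-stable. It is the locus $\theta_\mu\ne0$ in
$\overline{C^\mu}$.
\end{lem}

\begin{proof}
Write $M_\mu=M_J$, and let $j_i$ be the least positive $j\equiv i\pmod n$ outside
$J$. A module in $C^\mu$ has unique generators
$e_{j_i}+\sum_{j\in J,\,j<j_i}x_{ij}e_j$ $(1\le i\le n)$, and the $x_{ij}$ are
arbitrary. So $C^\mu$ is an affine space. For $1\le i\le n$,
\[
V_{i+nr}=\operatorname{im}B+\dots+\operatorname{im}A^{r-1}B
+A^rB\langle e_1,\dots,e_i\rangle .
\]
This space is unchanged by $A\mapsto A+B\psi$ and by $B\mapsto Bh^{-1}$, which
gives the $H$-stability.

By \eqref{eq:Itrans}, the tangent spaces of $C^\mu$ and $\I M_\mu$ at $M_\mu$
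span $T_{M_\mu}\Q$. Their $\rho$-weights have opposite signs, so they are
complementary, and the codimension is $|\mu|$. Finally, on $\overline{C^\mu}$ we
have $\dim V_j\le|J\cap[1,j]|$ for all $j$. Equality holds for all $j$ exactly
when $\theta_\mu\ne0$.
\end{proof}

\subsection{The dual bases}\label{sec:dual}
Apply functorial resolution of singularities and principalization
\cite[Chapter 3]{Kol} to the preimage of $\overline{C^\mu}$ in $\tilde\Q$ and to
its boundary. All centres are $H$-stable, so the blow-ups descend to $\Q$. We
obtain a smooth variety $W^\mu$ and a projective $T$-equivariant morphism
$\pi_\mu:W^\mu\to\Q$ with image $\overline{C^\mu}$. It is an isomorphism over
$C^\mu$, and $\partial W^\mu=W^\mu\setminus\pi_\mu^{-1}(C^\mu)$ is an snc
divisor. Since $H$ is connected, every face $S$ of $W^\mu$ comes from an
$H$-stable variety. Therefore
\begin{equation}\label{eq:face}
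d\pi_\mu(T_wS)\supset\mathcal D_{\pi_\mu(w)}\qquad(w\in S).
\end{equation}
Define classes in $K_T(\Q)$ by
\[
\xi^\mu=[R\pi_{\mu*}\O(-\partial W^\mu)],\qquad \eta^\mu=[R\pi_{\mu*}\O].
\]

Let $Y$ be smooth and projective of pure dimension, with a possibly empty snc
divisor $\partial Y$. Call $f:Y\to\Q$ \emph{transverse} if its restriction to
each face of $Y$ is transverse to the restriction of $\pi_\mu$ to each face of
$W^\mu$. In that case $W=Y\times_\Q W^\mu$ is smooth and projective, and is empty
or of pure dimension $\dim Y-|\mu|$. If $E$ and $E'$ are the preimages of
$\partial W^\mu$ and $\partial Y$, then $E+E'$ is a reduced snc divisor.
Transverse maps are Tor-independent, so base change and the projection formula
give
\begin{equation}\label{eq:bc}
\chi(Y,\mathcal F\otimes f^*\xi^\mu)=\chi(W,\mathcal F(-E)),\qquad
\chi(Y,\mathcal F\otimes f^*\eta^\mu)=\chi(W,\mathcal F)
\end{equation}
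for $\mathcal F\in K(Y)$. The same holds for $\chi_T$ when $f$ and $\mathcal F$
are equivariant. By \eqref{eq:Itrans} and \eqref{eq:face}, the map $f_\lambda$ is
transverse.

We now connect this with symmetric functions. For $\mathbf d\in\Z_{\ge0}^n$ with
$|\mathbf d|=\ell$, put $\Omega^{\mathbf d}=\prod_i\Omega(b_i)^{d_i}$. These
series are linearly independent over $\operatorname{Frac}R$, because the
specialization $h_r\mapsto x^r/r!$ turns them into distinct exponentials. Let
$\mathcal M$ be their span, which has dimension $|\Par^k_\ell|$.

The $T$-fixed points of $\Q$ are the modules $M=\bigoplus_i q_i\C[t]e_i$ with
$q_i$ monic. Put $\mathbf d(M)=(\deg q_i)_i$. The fixed points with given
$\mathbf d$ form a connected variety. Hence, for $\xi\in K_T(\Q)$, we can define a
linear form on $\mathcal M$ by
$\langle\Omega^{\mathbf d(M)},\xi\rangle=\xi|_M$.

Suppose that $T$ acts on $Y$ with finitely many fixed points, and that $f$ is
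equivariant. For $\mathcal F\in K_T(Y)$, put
\[
[Y,\mathcal F]=\sum_{x\in Y^T}\frac{\mathcal F|_x}{\lambda_{-1}(T_x^*Y)}\,
\Omega^{\mathbf d(f(x))}\in\mathcal M .
\]
The Atiyah--Bott localization formula says that
\begin{equation}\label{eq:AB}
\langle[Y,\mathcal F],\xi\rangle=\chi_T(Y,\mathcal F\otimes f^*\xi).
\end{equation}

\begin{lem}\label{lem:BS}
We have $[Z_\lambda,\O]=\tau^\ell\gt_\lambda(y|b)$ and
$[Z_\lambda,\O(-\partial Z_\lambda)]=\tau^\ell\gk_\lambda(y|b)$.
\end{lem}

\begin{proof}
The fixed points of $Z_\lambda$ correspond to the subwords of \eqref{eq:word}
that keep every $\tau$. The point with product $w$ maps to $wF$, and
$w(1)=\Omega^{\mathbf d(wF)}$ by induction on the word. The tangent weight
contributed by a letter $s_i$ is $w'(\alpha_i)$, where $w'$ is the product of the
subword up to and including that position. Expanding each
$D_i=(1+s_i)(1-e^{-\alpha_i})^{-1}$ gives the first formula, for this word and
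for all its subwords keeping every $\tau$. The faces of $Z_\lambda$ are the
varieties of these subwords. So the second formula follows from $T_i=D_i-1$ by
inclusion--exclusion.
\end{proof}

The next result is the analogue on $\Q$ of the known duality between Schubert and
opposite Schubert classes; compare \cite{Bri} and \cite[Theorem 2.4]{Ku2}.

\begin{prop}\label{prop:dual}
For $\lambda,\mu\in\Par^k_\ell$,
\[
\langle\tau^\ell\gt_\lambda(y|b),\xi^\mu\rangle
=\langle\tau^\ell\gk_\lambda(y|b),\eta^\mu\rangle=\delta_{\lambda\mu}.
\]
In particular, each of the two families is a basis of $\mathcal M$.
\end{prop}

\begin{proof}
Let $W=Z_\lambda\times_\Q W^\mu$, and let $U=W\setminus E=f_\lambda^{-1}(C^\mu)$.
Decompose $Z_\lambda$ into Bia{\l}ynicki-Birula cells according to the limit
under $\rho(s)$ as $s\to\infty$. These cells are affine spaces, and $U$ is the
union of those whose fixed point lies over $M_\mu$. Exactly one cell of
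$Z_\lambda$ has dimension $0$. It is the fixed point that attracts a dense set as
$s\to0$, and it lies over $M_\lambda$.

By Deligne's mixed Hodge theory \cite{PS}, $H^i(W,\O(-E))$ is the degree $0$
graded piece of the Hodge filtration on $H^i_c(U,\C)$. Thus the connected group
$T$ acts trivially on it. The alternating sum of the dimensions of these graded
pieces is additive over decompositions into locally closed subsets, and equals
$\delta_{m0}$ for $\C^m$. Hence $\chi_T(W,\O(-E))=\delta_{\lambda\mu}$. With
\eqref{eq:bc}, \eqref{eq:AB}, and Lemma \ref{lem:BS}, this proves the first
assertion.

The set $U$ is dense in $W$, and it is nonempty if and only if
$\mu\le_k\lambda$. Each of its points flows within $U$ to the connected fibre
$f_\lambda^{-1}(M_\mu)$. So if $\mu\le_k\lambda$, then $W$ is irreducible and
contains a dense affine space. It is therefore rational, and $\chi_T(W,\O)=1$. We
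conclude that $\langle\tau^\ell\gt_\lambda(y|b),\eta^\mu\rangle$ is $1$ for
$\mu\le_k\lambda$ and $0$ otherwise. The second assertion follows by inverting
the sum in Theorem \ref{thm:ISY}.
\end{proof}

\subsection{A vanishing lemma}

\begin{lem}\label{lem:KV}
Let $W$ be smooth and projective of pure dimension $d$. Let $\phi:W\to X$ be a
morphism to a projective scheme, generically finite on each component of $W$, and
let $\mathcal A$ be an ample line bundle on $X$.
\begin{enumerate}
\item $(-1)^d\chi(W,\phi^*\mathcal A^{-1})\ge0$.
\item If a reduced snc divisor $D$ is the zero set of a section of
$\phi^*\mathcal A$, then $(-1)^d\chi(W,\O(-D))\ge0$.
\end{enumerate}
\end{lem}

\begin{proof}
We may assume that $W$ is connected and $d>0$. The Kawamata--Viehweg theorem
\cite{EV} states that $H^i(W,\O(-\lceil L\rceil))=0$ for $i<d$, whenever $L$ is a
nef and big $\mathbb Q$-divisor whose fractional part has snc support. The bundle
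$\phi^*\mathcal A$ is nef and big, which gives (1). For (2), let $L$ be a small
positive rational multiple of the divisor of the section, so that
$\lceil L\rceil=D$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:BMS}}
Take $\ell\ge\max(1,\ell(\lambda),\ell(\kappa))$. The Cauchy identity gives
\begin{equation}\label{eq:cauchy}
G_\kappa^\perp\prod_{i=1}^\ell\Omega(z_i)
=G_\kappa(z_1,\dots,z_\ell)\prod_{i=1}^\ell\Omega(z_i).
\end{equation}
Let $G_\kappa(\V)$ be the value of the polynomial $G_\kappa(z_1,\dots,z_\ell)$ at
$z_i=1-\mathcal L_i^{-1}$, where the $\mathcal L_i$ are the $K$-theoretic Chern
roots of $\V$. At a $T$-fixed point $M$, the operators $G_\kappa^\perp$ and
$\sigma^{-1}$ multiply $\Omega^{\mathbf d(M)}$ by $G_\kappa(\V)|_M$ and
$\det\V^{-1}|_M$. By Lemma \ref{lem:BS},
\[
G_\kappa^\perp\tau^\ell\gt_\lambda(y|b)=[Z_\lambda,f_\lambda^*G_\kappa(\V)],\qquad
\sigma^{-1}\tau^\ell\gt_\lambda(y|b)=[Z_\lambda,f_\lambda^*\det\V^{-1}].
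\]
Expand these by Proposition \ref{prop:dual}. By \eqref{eq:AB} the coefficients
lie in $R$, so we may set $b=0$. Since $\sigma=\sum_rh_r^\perp$ commutes with
$G_\kappa^\perp$, Theorem \ref{thm:main} yields
\begin{align}
G_\kappa^\perp\tfg_\lambda&=\sum_{\mu\in\Par^k_\ell}
\chi\bigl(Z_\lambda,f_\lambda^*(G_\kappa(\V)\otimes\xi^\mu)\bigr)\,\tfg_\mu,
\label{eq:c}\\
\tfg_\lambda&=\sum_{\mu\in\Par^k_\ell}
\chi\bigl(Z_\lambda,f_\lambda^*(\det\V^{-1}\otimes\eta^\mu)\bigr)\,\gk_\mu .
\label{eq:e}
\end{align}

\emph{Proof of} (1). Embed $\Q(t^\ell)$ in the Grassmannian $\mathbb G$ of
$\ell$-dimensional quotients of $F/t^NF$, with $N$ large. On $\mathbb G$, the
class $G_\kappa(\V)$ is that of the structure sheaf of a Schubert variety of
codimension $|\kappa|$ \cite[\S8]{Bu}. This variety has rational singularities.
Let $S$ be a resolution of it, mapped to $\mathbb G$ by a general translate. By
Kleiman's transversality theorem, $Y=Z_\lambda\times_{\mathbb G}S$ is smooth and
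projective, and is empty or of pure dimension $|\lambda|-|\kappa|$. By the same
theorem, the loci of $Y$ over $\partial Z_\lambda$ and over the exceptional locus
of $S$ have smaller dimension. So $f:Y\to\Q(t^\ell)$ is injective on a dense open
set $Y^\circ$. By base change, the coefficient in \eqref{eq:c} is
$\chi(Y,f^*\xi^\mu)$.

This number does not change when $f$ is replaced by $gf$ with $g$ in the
connected group $\mathcal G_{t^\ell}$. Let $Y'$ be either $Y$ or a stratum of a
smooth stratification of $Y\setminus Y^\circ$. By Lemma \ref{lem:trans} and
\eqref{eq:face}, the action map $\mathcal G_{t^\ell}\times Y'\to\Q$ is transverse
to every face of $W^\mu$. By generic smoothness, so is $gf|_{Y'}$ for general $g$.

For such $g$, the fibre product $W=Y\times_\Q W^\mu$ is empty or of pure
dimension $|\lambda|-|\kappa|-|\mu|$, and the preimage of $Y^\circ$ is dense in
it. Thus $W\to\Q(t^\ell)$ is injective on a dense open set. By Lemma
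\ref{lem:cell}, $E$ is the zero set of $\theta_\mu$. Now (1) follows from
\eqref{eq:bc} and Lemma \ref{lem:KV} (2).

\emph{Proof of} (2). We have
$G_{(1^\ell)}(z_1,\dots,z_\ell)=z_1\cdots z_\ell$ and
$\Delta^{k+1}(\lambda+(1^\ell))=\Delta^k(\lambda)$. So \eqref{eq:coef} at $b=0$
and \eqref{eq:cauchy} give the shift invariance of \cite{BMS}:
\[
\tfg_\lambda=G_{(1^\ell)}^\perp\,\tilde{\mathfrak g}^{(k+1)}_{\lambda+(1^\ell)} .
\]
Apply (1) with $k+1$ in place of $k$.

\emph{Proof of} (3). Since $f_\lambda$ is transverse, the coefficient in
\eqref{eq:e} is $\chi(W,\det\V^{-1})$ for $W=Z_\lambda\times_\Q W^\mu$. This
variety is empty or of pure dimension $|\lambda|-|\mu|$, and $W\to\Q(t^\ell)$ is
injective away from $E+E'$. Apply Lemma \ref{lem:KV} (1). \qed

\subsection{Proof of Theorem \ref{thm:prod}}

\subsubsection{The structure constants as Euler characteristics}
Choose positive multiples $\ell_1\ge\ell(\lambda)$ and $\ell_2\ge\ell(\mu)$ of
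$n$. Put $\ell=\ell_1+\ell_2$ and $p=t^{\ell_1}(t-1)^{\ell_2}$. Use the Chinese
remainder theorem, with $t-1$ as the coordinate at the point $1$. It gives
$T$-equivariant identifications
\[
\Q(p)=\Q(t^{\ell_1})\times\Q(t^{\ell_2}),\qquad \V=\V_1\oplus\V_2,\qquad
\mathcal G_p=\mathcal G_{t^{\ell_1}}\times\mathcal G_{t^{\ell_2}},
\]
where $\Q(t^{\ell_i})$ lies in the Quot scheme for $\ell_i$. Let
$Y=Z_\lambda\times Z_\mu$, with the product boundary $\partial Y$, and let
$f=f_\lambda\times f_\mu:Y\to\Q(p)\subset\Q$.

The vector $\mathbf d$ is additive on the two factors, and $\tau^n$ is
multiplication by $\Omega_n$. Therefore Lemma \ref{lem:BS} gives
\[
[Y,\O]=\tau^\ell\bigl(\gt_\lambda(y|b)\gt_\mu(y|b)\bigr),\qquad
[Y,\O(-\partial Y)]=\tau^\ell\bigl(\gk_\lambda(y|b)\gk_\mu(y|b)\bigr).
\]
By Proposition \ref{prop:dual} and \eqref{eq:AB}, only $\nu\in\Par^k_\ell$ occur
in the two products, and
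\begin{equation}\label{eq:struct}
\tilde c_{\lambda\mu}^{\,\nu}=\chi_T(Y,f^*\xi^\nu),\qquad
c_{\lambda\mu}^\nu=\chi_T\bigl(Y,\O(-\partial Y)\otimes f^*\eta^\nu\bigr).
\end{equation}
Scalar matrices act trivially on the varieties and sheaves in \eqref{eq:struct}.
So both constants are Laurent polynomials in the $e^{\alpha_i}$. Let
$c=\chi_T(Y,\mathcal F)$ be either of them, and expand it as a power series
\[
c=\sum_{\mathbf j\in\Z_{\ge0}^k}c_{\mathbf j}\prod_{i=1}^k(1-e^{-\alpha_i})^{j_i}.
\]
Put $d=|\lambda|+|\mu|-|\nu|$. We claim that
\begin{equation}\label{eq:claim}
(-1)^{d+|\mathbf j|}c_{\mathbf j}\ge0\qquad\text{for all }\mathbf j.
\end{equation}

\subsubsection{Mixing spaces}
Fix $\mathbf j$, and let $\PP=\prod_i\PP^{j_i}$. Let $\partial\PP$ be the sum of
one hyperplane from each factor of positive dimension. The $\alpha_i$ form part
of a basis of the character lattice. So there is a principal $T$-bundle on $\PP$
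for which the line bundle associated with $e^{\alpha_i}$ is
$\O_{\PP^{j_i}}(1)$. We denote associated bundles and classes by a subscript
$\PP$. Since
$\chi(\PP^j,(1-[\O(-1)])^m\,[\O(-1)])=\delta_{jm}$, we have
\begin{equation}\label{eq:mix}
c_{\mathbf j}=\chi\bigl(Y_\PP,\mathcal F_\PP(-\partial\PP)\bigr).
\end{equation}

Let $N^+\subset B^+$ be the unipotent radical, with Lie algebra $\mathfrak n^+$.
The weights of $\mathfrak n^+$ are sums of simple roots, so $\mathfrak n^+_\PP$
is globally generated. Put $\Gamma=H^0(\PP,\mathfrak n^+_\PP)^{\oplus2}$. An
element $\gamma=(\gamma_1,\gamma_2)\in\Gamma$ acts on $\Q(p)_\PP$ fibrewise,
through $(1+\gamma_1,1+\gamma_2)\in N^+\times N^+\subset\mathcal G_p$. Let
$f_\gamma=\gamma\circ f_\PP:Y_\PP\to\Q_\PP$. Euler characteristics are constant
in connected families, so we may compute \eqref{eq:mix} with $f_\gamma$ in place
of $f_\PP$.

\subsubsection{Transversality}
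Let $S'$ be a face of $Y$. It is stable under $\I\times\I$. For $u\in N^+$, we
have
\[
\mathfrak n^++\operatorname{Ad}_u\operatorname{Lie}\I
=\operatorname{Ad}_u(\mathfrak n^++\operatorname{Lie}\I)=\mathfrak{gl}_n[[t]].
\]
Hence, at any point with image $M$, the differential of the action map
$N^+\times N^+\times S'\to\Q$ has image containing $\mathfrak g_p\cdot M$. By
Lemma \ref{lem:trans} and \eqref{eq:face}, this map is transverse to every face
$S$ of $W^\nu$.

The space $\Gamma$ surjects onto each fibre of $(\mathfrak n^+_\PP)^{\oplus2}$.
So, for every face $\PP'$ of $\PP$, the map
$\Gamma\times S'_{\PP'}\to\Q_{\PP'}$ is transverse to
$S_{\PP'}\to\Q_{\PP'}$. Apply generic smoothness to the projections of these
finitely many fibre products to $\Gamma$. For general $\gamma$, we find that
\[
W=Y_\PP\times_{\Q_\PP}W^\nu_\PP\qquad(\text{formed using }f_\gamma)
\]
is smooth and projective, and is empty or of pure dimension $d+|\mathbf j|$.
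Moreover, the preimages $E$, $E'$, $E''$ of $\partial W^\nu$, $\partial Y$,
$\partial\PP$ add up to a reduced snc divisor. As in \eqref{eq:bc},
\[
c_{\mathbf j}=\begin{cases}
\chi(W,\O(-E-E''))&\text{if }c=\tilde c_{\lambda\mu}^{\,\nu},\\
\chi(W,\O(-E'-E''))&\text{if }c=c_{\lambda\mu}^\nu .
\end{cases}
\]

\subsubsection{The signs}
The map $\phi:W\to\Q(p)_\PP$ induced by $f_\gamma$ is injective away from $E+E'$.
The eigenvector $\theta_\nu$ defines a section of $(\det\V)_\PP$ twisted by a
line bundle from $\PP$. This bundle is relatively ample over $\PP$, and the
pullback of the section by $\phi$ vanishes exactly on $E$. Multiply the section
by a high power of the equation of $\partial\PP$. The result is a section of an
ample line bundle on $\Q(p)_\PP$, and its pullback vanishes exactly on $E+E''$.
Lemma \ref{lem:KV} (2) now proves \eqref{eq:claim} for
$\tilde c_{\lambda\mu}^{\,\nu}$.

For $c_{\lambda\mu}^\nu$, argue in the same way with the map
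$\gamma^{-1}\circ\phi$ and the section $\theta_\lambda\otimes\theta_\mu$ of
$\det\V_1\otimes\det\V_2=\det\V$, whose pullback vanishes exactly on $E'$. This
completes the proof of \eqref{eq:claim}.

By \eqref{eq:claim}, $(-1)^dc$ is a power series in the $x_i=e^{-\alpha_i}-1$
with nonnegative integer coefficients. Set every $x_i$ equal to $x$. We get a
Laurent polynomial in $1+x$ whose Taylor coefficients at $0$ are nonnegative. A
pole at $x=-1$ would make these coefficients eventually alternate in sign, so it
is a polynomial. No cancellation occurs in this substitution, so only finitely
many $c_{\mathbf j}$ are nonzero. Thus $(-1)^dc\in R_+$. \qed

\section{Relation to quantum $K$-theory}\label{sec:QK}

In this section $T$ is the torus of $SL_n$. Let $\O^w$ $(w\in S_n)$ be the
Schubert classes of $QK_T(SL_n/B)$, with $\O^w$ of codimension $\ell(w)$. Let
$Q_1,\dots,Q_k$ be the Novikov variables. Write elements of $\tilde S_n$ as
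$wt_\beta$, with $w\in S_n$ and $\beta$ in the coroot lattice, and put
$Q^{\alpha_i^\vee}=Q_i$.

\begin{thm}[Kato \cite{Ka1}; see also \cite{CL}]\label{thm:Kato}
There is an $R(T)$-algebra homomorphism
\[
K_*^T(\Gr)\longrightarrow QK_T(SL_n/B)[Q_1^{-1},\dots,Q_k^{-1}]
\]
that sends the Schubert structure sheaf of each minimal coset representative
$wt_\beta$ to $Q^\beta\O^w$.
\end{thm}

We match the equivariant parameters on the two sides through this map. For $n=2$,
Example \ref{ex:k1} then reads
$\O^{s_1}\star\O^{s_1}=(1-e^{-\alpha_1})\O^{s_1}+e^{-\alpha_1}Q_1$. The passage
from the affine statement to the quantum one is as in \cite{Ku2}.

\begin{proof}[Proof of Corollary \ref{cor:QK}]
Choose a strictly antidominant $\beta_0$ in the coroot lattice. Then
$ut_{\beta_0}=x_\lambda$ and $vt_{\beta_0}=x_\mu$ for some
$\lambda,\mu\in\Par^k$. By Theorems \ref{thm:ISY} and \ref{thm:Kato},
\[
\O^u\star\O^v=\sum_{x_\nu=wt_\beta}
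\tilde c_{\lambda\mu}^{\,\nu}\,Q^{\beta-2\beta_0}\,\O^w .
\]
Translations have even length, so
$|\lambda|+|\mu|-|\nu|\equiv\ell(u)+\ell(v)-\ell(w)\pmod2$. The corollary now
follows from Theorem \ref{thm:prod}.
\end{proof}

\end{document}
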